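\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathcal{C}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Menu}{\mathcal{M}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\RP}{\mathsf{RP}}
\newcommand{\sm}{\setminus}
\newcommand{\eps}{\epsilon}

\title{Amplified Hardness of Approximation\\ for All Universally Truthful Mechanisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a good truthful combinatorial auction cannot avoid answering
demand queries. Take any class of valuations closed under scaling, relabeling
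and disjoint union. Suppose it is APX-hard to find a single player's favorite
bundle when all items have the same price. Then, unless $\NP=\RP$, every
polynomial-time universally truthful mechanism for the class loses a factor
polynomial in the number of players, and a factor polynomial in the number of
items. The mechanism need not be based on VCG. The proof shows that every
mechanism with a better guarantee has a menu in which a large posted-price
sale is hidden.

As a consequence we classify all bidding languages whose valuations are sums
of terms from a finite list. If every term is supermodular, a polylogarithmic
approximation is possible. Otherwise the loss is polynomial. The loss stays
polynomial for coverage valuations that are arbitrarily close to additive,
although for these a trivial algorithm is almost optimal.
\end{abstract}

\section{Introduction}

Which bidding languages can be auctioned truthfully, in polynomial time, and
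with a good welfare guarantee? Consider a combinatorial auction with $k$
players and $m$ items. The VCG mechanism is truthful and optimal, but it has
to solve an NP-hard problem. Selling all items as one bundle is truthful and
fast, but guarantees only a $1/k$ fraction of the optimum. Whether much can be
done between these extremes is among the oldest questions in algorithmic
mechanism design~\cite{NR01}.

For mechanisms built on VCG payments, Dughmi, Fu and Kleinberg~\cite{DFK09}
gave a general answer. In any class of valuations with a few closure
properties, APX-hardness of the two-player problem is amplified to a barrier
at $1/k$ for maximal-in-range mechanisms. Other mechanisms can do far better.
If the players can answer \emph{demand queries}, that is, name a favorite
bundle at given item prices, then posted prices give universally truthful
mechanisms that lose only a factor $O((\log\log m)^3)$ for subadditive
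valuations~\cite{AKS21} and $O(\log\log m)$ for XOS valuations~\cite{RS26}.

Demand queries, however, are NP-hard in many explicit languages. One may hope
to get around them by offering each player a cleverly designed menu, over
which optimization is easy. Dobzinski and Vondr\'ak~\cite{DV12} ruled this out
for a specially built language, in which a valuation can contain a description
of the mechanism itself. They asked for impossibility results for specific
languages, such as coverage valuations.

\subsection{Our contributions}

We give a general amplification theorem that makes no assumption about the
form of the mechanism. Like the theorem of~\cite{DFK09}, it applies to
\emph{regular} classes of valuations (Definition~\ref{def:regular}). Its
hypothesis concerns a single player who faces a price of $1$ on every item.

\begin{definition}
A valuation class $\C$ is \emph{demand-hard with gap $\eta\in(0,1)$} if the
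following task is NP-hard: given $v\in\C$ on $n$ items, find a set $T$ with
\begin{equation}\label{eq:demand}
 v(T)-|T|\ \ge\ \max_{T'}\bigl(v(T')-|T'|\bigr)-\eta n .
\end{equation}
\end{definition}

Consider the two-player auction between $v$ and a player who values every item
at $1$. Giving $T$ to the first player and the rest to the second yields
welfare $v(T)-|T|+n$. So $\C$ is demand-hard whenever this special case of the
two-player problem is APX-hard.

\begin{theorem}\label{thm:main}
Let $\C$ be a regular class that is demand-hard with gap $\eta$. There are
constants $\gamma=\Omega(\eta^2/\log(2/\eta))$ and $k_0$ such that, unless
$\NP=\RP$:
\begin{enumerate}
\item[(a)] for every fixed $k\ge k_0$, no polynomial-time universally truthful
mechanism for $k$ players with valuations in $\C$ has approximation ratio
$k^{-\gamma}$;
\item[(b)] when the number of players is part of the input, no such mechanism
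has approximation ratio $m^{-\gamma}$.
\end{enumerate}
\end{theorem}

For a regular class of subadditive valuations, the demand problem therefore
governs what truthful mechanisms can achieve. If demand queries can be
answered exactly in polynomial time, the loss is at most a power of
$\log\log m$~\cite{AKS21}. If they are APX-hard at a uniform price, the loss
is $m^{\Omega(1)}$. The latter bound is tight up to the exponent, since value
queries suffice for a loss of $O(\sqrt m)$~\cite{DNS10}.

For a large family of languages we get a complete classification. A
\emph{term} is a monotone, normalized, rational-valued function on the subsets
of a finite set, whose size is its \emph{arity}. A \emph{finite language} $\G$
is a finite set of terms that includes the term of arity one and value $1$.
The valuations in $\C(\G)$ are the nonnegative rational combinations of terms
of $\G$, each applied to a tuple of distinct items. They are given by listing
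the summands.

\begin{theorem}\label{thm:dichotomy}
Let $\G$ be a finite language whose terms have arity at most $r$.
\begin{enumerate}
\item[(a)] If every term of $\G$ is supermodular, then $\C(\G)$ has a
polynomial-time universally truthful mechanism with ratio
$\Omega(1/\log^{2r}m)$.
\item[(b)] Otherwise there is $\gamma>0$ such that no polynomial-time
universally truthful mechanism for $\C(\G)$ has ratio $m^{-\gamma}$, unless
$\NP=\RP$.
\end{enumerate}
\end{theorem}

A term that is both subadditive and supermodular is additive. So a finite
language of subadditive terms is either additive, in which case VCG is optimal
and efficient, or polynomially hard for truthful mechanisms.

An arbitrarily small departure from additivity is enough. For a rational
$\theta\in(0,1]$, let $\Q_\theta$ consist of the valuations
\[
 v(S)=\sum_{j\in S}a_j-\sum_{\{i,j\}\subseteq S}c_{ij},
 \qquad\text{where } c_{ij}=c_{ji}\ge0
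 \text{ and }\sum_{i\ne j} c_{ij}\le\theta a_j\text{ for all }j .
\]
These are coverage valuations in which each element is covered by at most two
items.

\begin{theorem}\label{thm:near}
For every $\theta$, welfare maximization over $\Q_\theta$ has a
polynomial-time algorithm with ratio $1-\theta/2$. Yet there is
$\gamma=\Omega(\theta^2/\log(2/\theta))$ such that no polynomial-time
universally truthful mechanism for $\Q_\theta$ has ratio $m^{-\gamma}$, unless
$\NP=\RP$.
\end{theorem}

Our lower bounds have three limits. First, they concern universal truthfulness
and worst-case running time. Coverage valuations do have a
truthful-in-expectation mechanism with ratio $1-1/e$ that runs in expected
polynomial time~\cite{DRY11}. Second, we do not determine the best exponent.
Third, Theorem~\ref{thm:main} leaves open the regular classes whose demand
queries are NP-hard but which are not demand-hard in our sense.

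\subsection{Our techniques}

Once the other reports and the coins are fixed, a truthful mechanism offers a
player a \emph{menu}: a family $\Menu$ of bundles with prices $p(S)$, from
which the player receives a best one. Shattering lemmas show that a rich menu
offers every subset of some large set of items. This does not suffice here,
because the prices are arbitrary and may drown out the hard instance. Nor can
we build the prices into the valuation, as in~\cite{DV12}, since a regular
class may be very poor. All we can do is place the hard valuation on a set $J$
of items and an additive valuation $b$ on the others. We need to choose $J$
and $b$ so that the effective prices on $J$ are almost linear.

\begin{definition}\label{def:posted}
Let $J$ be a set of $n$ items, let $b$ be an additive valuation on the
remaining items, and let $s>0$. The triple $(J,b,s)$ is an
\emph{$\eta$-posted price} in the menu $(\Menu,p)$ if there is a number $U$
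such that:
\begin{enumerate}
\item[(P1)] every $S\in\Menu$ satisfies $b(S\sm J)-p(S)\le U-s|S\cap J|$;
\item[(P2)] for every $T\subseteq J$, some $S\in\Menu$ with $S\supseteq T$
satisfies $b(S\sm J)-p(S)\ge U-s|T|-\eta sn$.
\end{enumerate}
\end{definition}

We prove that every mechanism with ratio $k^{-\gamma}$ has a menu containing
an $\eta$-posted price on polynomially many items, and that one can be found
by sampling. We give the players additive valuations whose item values follow
a steep power law. For a suitable value $s$, we let $J$ consist of $n$ random
items of value $s$ in the bundle that a player receives. Then (P1) just says
that this bundle is optimal.

The main work is (P2), for which we use an encoding argument. Suppose that
(P2) fails. We move the values of the items of $J$, one at a time, to points
at which the player takes them. The sum of these values barely increases, but
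the failure of (P2) forces them to become uneven, so their product drops.
Under a steep power law the new valuation is then exponentially more likely
than the old one. On the other hand, the process can be run backwards with few
guesses, because each moved item lies in a nearly optimal bundle. Hence
failures are rare.

\subsection{History of these results}

Lower bounds by shattering go back to Papadimitriou, Schapira and
Singer~\cite{PSS08}, and were developed for VCG-based auctions
in~\cite{DFK09,BDF10}. The main theorem of~\cite{DFK09} is not implied by
ours. It has a weaker hardness hypothesis, reaches the exact ratio $1/k$, and
covers some truthful-in-expectation mechanisms. In exchange, it applies only
to mechanisms that maximize over a fixed range.

The idea of running a mechanism on random additive valuations and attacking
one of the resulting menus is due to Dobzinski~\cite{Dob11}, who used it for
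value queries. It was carried over to truthfulness in expectation
in~\cite{DuV11} and to succinct valuations in~\cite{DV12,DSS18}. These works
obtain stronger bounds than ours (up to $m^{1/2-\eps}$ for submodular
valuations, or against a wider class of mechanisms), for valuations designed
for the proof. Cai, Thomas and Weinberg~\cite{CTW20} show that approximate
demand queries suffice for posted-price mechanisms if truthfulness is relaxed.

The dividing line in Theorem~\ref{thm:dichotomy} is familiar from Boolean
valued constraint satisfaction~\cite{CCJK06}. The positive half of that
theorem uses standard sampling and posted-price arguments~\cite{DNS06,FGL15},
and is included to complete the classification. A polylogarithmic
truthful-in-expectation mechanism for hypergraph valuations appears
in~\cite{ABDR12}.

\section{Preliminaries}

\subsection{Combinatorial Auctions}

The set of items is $M=[m]$. A \emph{valuation} is a monotone function
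$v:2^M\to\mathbb{Q}_{\ge0}$ with $v(\emptyset)=0$. An allocation gives
disjoint bundles $S_1,\dots,S_k$ to the players and has welfare
$\sum_i v_i(S_i)$. We write $\OPT$ for the largest welfare. A mechanism has
\emph{ratio} $\rho$ if its expected welfare is at least $\rho\cdot\OPT$ on
every input. We write $x_+$ for $\max(x,0)$.

\subsection{Valuation Classes}

If $v$ and $v'$ are valuations on disjoint sets $X$ and $X'$, their
\emph{disjoint union} is the valuation
$(v\oplus v')(S)=v(S\cap X)+v'(S\cap X')$ on $X\cup X'$.

\begin{definition}[\cite{DFK09}]\label{def:regular}
A class of valuations is \emph{regular} if it contains the valuation with one
item of value $1$, and is closed under multiplication by nonnegative scalars,
disjoint union, and relabeling of items.
\end{definition}

Every regular class contains all additive valuations. The classes $\C(\G)$ and
$\Q_\theta$ are regular.

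\subsection{Truthfulness and Menus}

A deterministic mechanism is \emph{truthful} if, whatever the others report,
each player maximizes value minus payment by reporting the true valuation. A
randomized mechanism is \emph{universally truthful} if it is truthful for
every setting $\omega$ of its random tape.

Fix $\omega$, a player $i$, and the reports of the other players. Let $\Menu$
be the family of bundles that $i$ can obtain with some report. Two reports
that obtain the same bundle $S$ must pay the same amount $p(S)$, as otherwise
one of the two types would lie. Truthfulness also implies that the report $v$
obtains a bundle maximizing $v(S)-p(S)$ over $\Menu$. This is the
\emph{taxation principle}, and $(\Menu,p)$ is the \emph{menu} of player $i$.
We assume nothing else about payments or tie-breaking.

\subsection{Technical Assumptions}

Valuations are given by finite descriptions, whose length is at least the
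number of items. Scalars are rational. We assume that evaluating a valuation,
and forming scalar multiples, relabelings and disjoint unions of lists of
valuations, all take polynomial time. A mechanism is \emph{polynomial-time} if
it computes the allocation in time polynomial in the input length on every
random tape.

\section{Amplified Hardness for Demand-Hard Valuations}\label{sec:main}

Theorem~\ref{thm:main} follows from a black-box reduction that needs no
complexity assumption.

\begin{theorem}\label{thm:reduction}
There is an absolute integer constant $c$ with the following property. For
every $\eta\in(0,1)$ there are $\delta=\Theta(\eta^2/\log(2/\eta))$ and $k_0$
such that the following holds for all $n\ge1$, $k\ge k_0$ and $m\ge(nk)^c$.

Let $\A$ be a universally truthful mechanism for $k$ players and $m$ items
over a regular class $\C$, with ratio $k^{-\delta/2}$ on additive valuations.
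Then a randomized algorithm, given $v\in\C$ on $n$ items and the ability to
run $\A$, finds a set $T$ satisfying~\eqref{eq:demand} with probability at
least $1/2$. Apart from the runs of $\A$, it takes time polynomial in $m$ and
the length of $v$.
\end{theorem}

Section~\ref{sec:graded} defines the random valuations on which we run $\A$.
Section~\ref{sec:menu} finds a menu, and a value $s$, for which we can control
the number of items of each value in every nearly optimal bundle.
Section~\ref{sec:hidden} states that such a menu contains a posted price.
Section~\ref{sec:finish} gives the reduction.

\subsection{Graded Valuations}\label{sec:graded}

Let $1/\delta=\lceil C\eta^{-2}\ln(2/\eta)\rceil$, and put $\lambda=1+\delta$
and $\Gamma=\eta^2/(16\delta)$. If the absolute constant $C$ is large enough,
then
\begin{equation}\label{eq:delta}
 \delta\le\eta^2/100
 \qquad\text{and}\qquad
 6000\cdot(3/4)^{\Gamma}\le\delta .
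\end{equation}
Choose $k_0\ge1/\delta$ so that every $k\ge k_0$ satisfies
\begin{equation}\label{eq:k0}
 \frac{k^{\delta/2}/3-1}{3\log_2k+1}\ \ge\ 3+\frac1\delta .
\end{equation}
Let $L$ be the least integer with $\lambda^L\ge4nk$, and let
$H=\lambda^{L+1}$. Let $D$ be the least power of two that is at least
$8kH(L+1)$, and let $\eps=\delta/(D+1)$. We have $H\le5nk$ and
$L\le H/\delta\le kH$. So $H$, $L$, $D$ and $1/\eps$ are all bounded by a
fixed power of $nk$. Put $u=H\sqrt{2m(2L+3)}$. Since $u$ grows only as
$\sqrt m$, there is an absolute constant $c$ such that $m\ge(nk)^c$ implies
\begin{equation}\label{eq:mlarge}
 \frac{2u+2nH}{\eps}+n\ \le\ \frac{m}{8kH}.
\end{equation}

A \emph{graded valuation} is specified by two independent random objects.
\begin{itemize}
\item The \emph{scale} $t=(t_0,\dots,t_L)$ has independent coordinates, with
$t_\ell$ uniform on the grid
$\{\lambda^\ell+\eps,\lambda^\ell+2\eps,\dots,\lambda^\ell+D\eps\}$. Thus
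$t_\ell$ and $t_\ell\pm\eps$ lie in
$[\lambda^\ell,\lambda^\ell+\delta]\subseteq[\lambda^\ell,\lambda^{\ell+1}]$.
\item The \emph{level vector} $z\in\{0,\dots,L\}^M$ has independent
coordinates, with $\Pr[z_j\ge\ell]=2^{-\ell}$ for $0\le\ell\le L$. Thus
$\Pr[z_j=\ell]=2^{-\ell-1}$ for $\ell<L$.
\end{itemize}
The valuation itself is additive: $a_{t,z}(S)=\sum_{j\in S}t_{z_j}$. We write
$N_\ell(S,z)$ for the number of items of $S$ that have level $\ell$ in $z$.

\subsection{Finding a Good Menu}\label{sec:menu}

A \emph{context} consists of a random tape for $\A$, a uniformly random player
$i$, independent graded valuations for the other players (each with its own
scale), and a scale $t$ for player $i$. The context determines a menu
$(\Menu,p)$ for player $i$, and this menu does not depend on $t$.

The \emph{utility} of $S\in\Menu$ at $z$ is $a_{t,z}(S)-p(S)$. Let $S(z)$ be
the bundle that player $i$ receives on reporting $a_{t,z}$. It has maximum
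utility at $z$.

\begin{lemma}\label{lem:menu}
With probability at least $1/k$, the context has the following property. There
are a level $\ell^*$ with $1/\delta\le\lambda^{\ell^*}\le k$, a number $w>0$,
and a set of \emph{typical} level vectors of total probability at least $1/2$,
such that for every typical $z$:
\begin{enumerate}
\item[(T1)] $N_{\ell^*}(S(z),z)\ge w/2+n$;
\item[(T2)] every $S\in\Menu$ whose utility at $z$ is within $2nH$ of the
maximum satisfies $N_\ell(S,z)+n\le2w\lambda^{\ell^*-\ell}$ for all $\ell$.
\end{enumerate}
\end{lemma}

We call such a context \emph{good}.

\begin{proof}
For a fixed context, put
\[
 \mu_\ell=\E_z\,N_\ell(S(z),z),\qquad \Psi=\max_\ell\lambda^\ell\mu_\ell .
\]
The bundles of the players are disjoint and $i$ is uniform. So, averaging over
contexts,
\begin{equation}\label{eq:count}
 \E\sum_\ell\mu_\ell\le m/k .
\end{equation}

\paragraph{The welfare guarantee.}
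Let $h=\lfloor\log_2k\rfloor$, so $h\le L$. Each item has level at least $h$
for some player with probability at least $1-(1-1/k)^k\ge1/2$. Since
$\log_2\lambda\ge\delta$, we get
$\E\,\OPT\ge m\lambda^h/2\ge mk^\delta/(2\lambda)$. The ratio of $\A$ and the
bound $t_\ell\le\lambda^{\ell+1}$ now give
\[
 \E\sum_\ell\lambda^\ell\mu_\ell\ \ge\ \frac{k^{\delta/2}}{3}\cdot\frac mk .
\]
Always $\mu_\ell\le m2^{-\ell}$. Hence $\Psi\le m$, and the levels above $3h$
contribute at most $m\sum_{\ell>3h}0.6^\ell\le6m/k^2\le m/k$ to the sum. The
other levels contribute at most $(3h+1)\Psi$. By~\eqref{eq:k0},
\begin{equation}\label{eq:psi}
 \E\,\Psi\ge(3+1/\delta)\,m/k .
\end{equation}

\paragraph{Stability of the scale.}
For any real vector $t'$, define
\[
 U(t',z)=\max_{S\in\Menu}\bigl(a_{t',z}(S)-p(S)\bigr),
 \qquad W(t')=\E_z\,U(t',z).
\]
The function $W$ is convex, and its slopes in each coordinate lie in $[0,m]$.
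Let $e_\ell$ be the $\ell$th unit vector, and put
\[
 A_\ell^-=\frac{W(t)-W(t-\eps e_\ell)}{\eps},\qquad
 A_\ell^+=\frac{W(t+\eps e_\ell)-W(t)}{\eps},\qquad
 \kappa_\ell=A^+_\ell-A^-_\ell .
\]
Evaluating the bundle $S(z)$ at the scales $t\pm\eps e_\ell$ shows that
$A^-_\ell\le\mu_\ell\le A^+_\ell$. Fix the menu and all coordinates of $t$
except $t_\ell$. The sum of $\kappa_\ell$ over the $D$ values of $t_\ell$
telescopes, and is at most $m$. Therefore $\E\,\kappa_\ell\le m/D$, and
\begin{equation}\label{eq:kappa}
 \E\Bigl[8H\sum_\ell\kappa_\ell\Bigr]\le m/k .
\end{equation}

\paragraph{Choosing the context.}
Let $X=\Psi-\delta^{-1}\sum_\ell\mu_\ell-8H\sum_\ell\kappa_\ell$.
By~\eqref{eq:count}, \eqref{eq:psi} and~\eqref{eq:kappa}, $\E X\ge2m/k$. As
$X\le m$, we have $X\ge m/k$ with probability at least $1/k$. We show that
every such context is good.

Choose $\ell^*$ with $\lambda^{\ell^*}\mu_{\ell^*}=\Psi$. Put
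$w=\mu_{\ell^*}$ and $w_\ell=w\lambda^{\ell^*-\ell}=\Psi\lambda^{-\ell}$.
From $X>0$ we get $\Psi\ge w/\delta$, so $\lambda^{\ell^*}\ge1/\delta$. From
$m/k\le\Psi\le m(\lambda/2)^{\ell^*}\le m\lambda^{-\ell^*}$ we get
$\lambda^{\ell^*}\le k$. For every $\ell$ we also have
\[
 \mu_\ell\le w_\ell,\qquad
 \kappa_\ell\le\frac{\Psi}{8H}\le\frac{w_\ell}8,\qquad
 w_\ell\ge\frac{m}{kH}.
\]
In particular $A^+_\ell\le9w_\ell/8$ for all $\ell$, and
$A^-_{\ell^*}\ge7w/8$.

\paragraph{Typical vectors.}
Call $z$ typical if $|U(t',z)-W(t')|\le u$ for each of the $2L+3$ scales
$t'\in\{t\}\cup\{t\pm\eps e_\ell:0\le\ell\le L\}$. Changing one coordinate of
$z$ changes $U(t',z)$ by at most $H$. By the Efron--Stein inequality,
$U(t',z)$ has variance at most $mH^2$. Chebyshev's inequality and a union
bound show that $z$ is typical with probability at least $1/2$.

Let $z$ be typical. Evaluating $S(z)$ at $t-\eps e_{\ell^*}$ and
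using~\eqref{eq:mlarge},
\[
 N_{\ell^*}(S(z),z)\ \ge\ \frac{U(t,z)-U(t-\eps e_{\ell^*},z)}{\eps}
 \ \ge\ \frac{7w}8-\frac{2u}\eps\ \ge\ \frac{3w}4+n .
\]
This gives (T1). If $S$ is as in (T2), then evaluating it at $t+\eps e_\ell$
gives
\[
 N_\ell(S,z)\ \le\ \frac{U(t+\eps e_\ell,z)-U(t,z)+2nH}{\eps}
 \ \le\ \frac{9w_\ell}8+\frac{2u+2nH}{\eps}\ \le\ \frac{5w_\ell}4-n .
 \qedhere
\]
\end{proof}

\subsection{The Hidden Posted Price}\label{sec:hidden}

The next lemma is the core of the argument. It is proved in
Appendix~\ref{app:hidden}.

\begin{lemma}\label{lem:hidden}
Fix a good context, and let $s=t_{\ell^*}$. Draw a level vector $z$. Let $J$
be a uniformly random sequence of $n$ distinct items of level $\ell^*$ in
$S(z)$, and let $b$ be the restriction of $a_{t,z}$ to $M\sm J$. With
probability at least $1/4$, such a sequence exists and $(J,b,s)$ is an
$\eta$-posted price in the menu.
\end{lemma}

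\subsection{Main Result}\label{sec:finish}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
One trial of the algorithm proceeds as follows.
\begin{enumerate}
\item Draw a context and a level vector $z$, and guess $\ell^*$ uniformly from
$\{0,\dots,L\}$. The bits of the random tape are drawn when first needed, and
are stored.
\item Run $\A$ with player $i$ reporting $a_{t,z}$. Form $J$, $b$ and $s$ as
in Lemma~\ref{lem:hidden}. If there are too few items to form $J$, output the
empty set.
\item Identify the items of $v$ with $J$. Run $\A$ again, with the same tape
and the same reports of the other players, but with player $i$ reporting
$(s\cdot v)\oplus b$. This valuation is in $\C$ by regularity.
\item If player $i$ receives $\hat S$, output $\hat T=\hat S\cap J$.
\end{enumerate}

Suppose that $(J,b,s)$ is an $\eta$-posted price, and let $T\subseteq J$
maximize $v(T)-|T|$. Let $S\supseteq T$ be the bundle given by (P2). We use,
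in order, (P1), the taxation principle, and (P2) together with the
monotonicity of $v$:
\begin{align*}
 U+s\bigl(v(\hat T)-|\hat T|\bigr)
 &\ \ge\ s\,v(\hat T)+b(\hat S\sm J)-p(\hat S)\\
 &\ \ge\ s\,v(S\cap J)+b(S\sm J)-p(S)\\
 &\ \ge\ U+s\bigl(v(T)-|T|-\eta n\bigr).
\end{align*}
So $\hat T$ satisfies~\eqref{eq:demand}.

By Lemmas~\ref{lem:menu} and~\ref{lem:hidden}, a trial succeeds with
probability at least $1/(4k(L+1))$. We run $4k(L+1)$ independent trials and
return the output with the largest $v(\hat T)-|\hat T|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\gamma=\delta/(4c)$. For (a), apply Theorem~\ref{thm:reduction} with
$m=(nk)^c$. For (b), apply it with $k=\max(n,k_0)$ and $m=k^{2c}$, so that
$m^{-\gamma}=k^{-\delta/2}$. In both cases a mechanism as in the statement
gives a randomized polynomial-time algorithm for~\eqref{eq:demand}. Its
failure probability can be made exponentially small by repeating it and
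keeping the best set. Thus $\NP\subseteq\mathsf{BPP}$, which implies
$\NP=\RP$.
\end{proof}

\section{Hardness Results for Explicit Bidding Languages}\label{sec:languages}

Maximum independent set is APX-hard in graphs of maximum degree
three~\cite{AK00}, and in these graphs the optimum is at least a quarter of
the vertices. So there is a constant $\xi>0$ for which it is NP-hard to find,
in such a graph $(V,E)$, an independent set of size within $\xi|V|$ of the
maximum.

For $S\subseteq V$, let $e(S)$ be the number of edges inside $S$. Deleting one
endpoint of each of these edges leaves an independent set of size at least
$|S|-e(S)$. Hence it is also NP-hard to maximize $|S|-e(S)$ to within an
additive $\xi|V|$.

\begin{proof}[Proof of Theorem~\ref{thm:near}]
Every $v\in\Q_\theta$ satisfies
$(1-\theta/2)\sum_{j\in S}a_j\le v(S)\le\sum_{j\in S}a_j$. So giving each item
$j$ to a player with the largest coefficient $a_j$ achieves ratio
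$1-\theta/2$.

For the lower bound, take a graph of maximum degree three and let the items be
its vertices. The valuation $v(S)=(1+\theta/3)|S|-(\theta/3)\,e(S)$ is in
$\Q_\theta$, and $v(S)-|S|=(\theta/3)(|S|-e(S))$. Thus $\Q_\theta$ is
demand-hard with gap $\theta\xi/3$, and Theorem~\ref{thm:main} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dichotomy}]
Part (a) is proved in Appendix~\ref{app:upper}. For part (b), let $g$ be a
term that is not supermodular, scaled so that its largest value is at most
$1/3$. There are a set $A$ and distinct elements $x,y\notin A$ with
\[
 \Delta:=g(A\cup\{x\})+g(A\cup\{y\})-g(A)-g(A\cup\{x,y\})>0 .
\]
Let $\alpha_x=g(A\cup\{x\})-g(A)$ and $\alpha_y=g(A\cup\{y\})-g(A)$. Both lie
in $[0,1/3]$.

Given a graph $(V,E)$ of maximum degree three, we build $v\in\C(\G)$. Every
vertex is an item. For each edge we add a copy of $g$, in which the two
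endpoints play the roles of $x$ and $y$, and new \emph{private} items play the
other roles. For a vertex $j$, let $\beta_j\le1$ be the sum over its edges of
$\alpha_x$ or $\alpha_y$, according to the role that $j$ plays. We then add an
additive valuation with these values:
\begin{itemize}
\item $1+\Delta-\beta_j$ on each vertex $j$;
\item $1$ on each private item whose role is in $A$;
\item $0$ on each other private item.
\end{itemize}

Consider the profit $v(T)-|T|$. Adding a private item whose role is in $A$
does not lower the profit, since it adds at least $1$ to the value. Removing
any other private item does not lower it either, since that loses at most
$1/3$ in value. After all these changes, a set whose vertices form $S$ has
profit
\[
 |E|\,g(A)+\Delta\bigl(|S|-e(S)\bigr).
\]
There are at most $2r|V|$ items. So $\C(\G)$ is demand-hard with gap
$\Delta\xi/(2r)$, and Theorem~\ref{thm:main} applies.
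\end{proof}

This proof uses only one term of $\G$. It therefore applies to every regular
class that is closed under (efficiently computable) addition and contains a
valuation that is not supermodular.

\appendix

\section{Proof of the Posted-Price Lemma}\label{app:hidden}

We prove Lemma~\ref{lem:hidden}. The good context is fixed throughout, so we
omit the scale $t$ from the notation. Note that $\ell^*<L$ and
$1/\delta\le s\le k+1$.

Let $y$ be a level vector, and let $T$ be a set contained in some bundle of
the menu. We write $U_T(y)$ for the largest utility at $y$ of a bundle in
$\Menu$ that contains $T$, and $S_T(y)$ for the lexicographically first bundle
attaining it. Put $U(y)=U_\emptyset(y)$.

A \emph{pair} $(z,J)$ consists of a typical vector $z$ and a sequence
$J=(j_1,\dots,j_n)$ of distinct items of level $\ell^*$ in $S(z)$. For every
pair, (P1) holds with $U=U(z)$, because $b(S\sm J)+s|S\cap J|-p(S)$ is the
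utility of $S$ at $z$. For $I\subseteq[n]$, call the pair \emph{$I$-bad} if
(P2), with this $U$, fails for $T=\{j_i:i\in I\}$. We fix $I$ and bound the
sum of $\Pr[z]$ over the $I$-bad pairs.

\subsection{Moving the items}

To \emph{raise $j$ under $T$ with cap $\ell$} means to increase $y_j$ by one,
repeatedly, for as long as $y_j<\ell$ and $j\notin S_T(y)$.

\begin{claim}\label{cl:raise}
If raising $j$ under $T$ ends with $y_j=\ell$, then it increases $U_T(y)$ by
at most $2\delta t_\ell$.
\end{claim}

\begin{proof}
We may assume that $y_j$ changed. When $y_j$ was $\ell-1$, the bundle $S_T(y)$
did not contain $j$, so it had the same utility as at the start. Hence $U_T$
did not grow before the last step. The last step adds at most
$t_\ell-t_{\ell-1}\le\delta\lambda^{\ell-1}+\delta\le2\delta t_\ell$.
\end{proof}

Given an $I$-bad pair $(z,J)$, let $T=\{j_i:i\in I\}$. Start from the vector
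$y^0$ obtained from $z$ by setting the levels of the items of $J\sm T$ to $0$,
and run two phases.
\begin{description}
\item[Phase 1.] For each $i\notin I$ in increasing order, raise $j_i$ under
$T$ with cap $\ell^*$. Call $j_i$ \emph{short} if it stops below $\ell^*$. Let
$y^1$ be the resulting vector. All items of $J$ that are not short, including
those of $T$, now have level $\ell^*$.
\item[Phase 2.] For each $i\in[n]$ in increasing order such that $j_i$ is not
short, raise $j_i$ under $\emptyset$ with cap $L$. Let $y^2$ be the resulting
vector.
\end{description}
Let $d_i=y^2_{j_i}-\ell^*$, and let $x_i=t_{\ell^*+d_i}$ be the final value of
$j_i$. The item $j_i$ is short exactly when $d_i<0$.

\begin{claim}\label{cl:pattern}
No item of $J$ reaches level $L$, and
\begin{equation}\label{eq:pattern}
 \sum_i\lambda^{d_i}\le2n,\qquad\sum_id_i\le-\Gamma n .
\end{equation}
\end{claim}

\begin{proof}
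We first show that the sum of the values barely increases. Since $y^1\le z$
coordinatewise, $U(y^1)\le U(z)$. Claim~\ref{cl:raise}, applied to Phase 2,
then gives $U(y^2)\le U(z)+2\delta\sum_ix_i$. The bundle $S(z)$ contains $J$,
so $U(y^2)\ge U(z)+\sum_ix_i-sn$. Therefore
\[
 \sum_ix_i\ \le\ \frac{sn}{1-2\delta}\ <\ 4nk\ \le\ t_L ,
\]
and no item reaches level $L$. Because $x_i/s\ge\lambda^{d_i-1}$, we also get
\begin{equation}\label{eq:mean}
 \sum_i\lambda^{d_i}\ \le\ \frac{\lambda n}{1-2\delta}\ \le\ (1+5\delta)n .
\end{equation}

Next we show that the values are uneven. Evaluating $S(z)$ at $y^1$ gives
$U_T(y^1)\ge U(z)-\sum_i(s-x_i)_+$. Claim~\ref{cl:raise}, applied to Phase 1,
gives $U_T(y^0)\ge U_T(y^1)-2\delta sn$. At $y^0$, each item of $J\sm T$ has
value $t_0\le2\le2\delta s$. So the bundle $S=S_T(y^0)$ contains $T$ and
satisfies
\[
 b(S\sm J)+s|T|-p(S)\ \ge\ U_T(y^0)-2\delta sn
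 \ \ge\ U(z)-\sum_i(s-x_i)_+-4\delta sn .
\]
Since the pair is $I$-bad, the left side is less than $U(z)-\eta sn$. Hence
$\sum_i(1-x_i/s)_+>(\eta-4\delta)n$. Moreover
$(1-x_i/s)_+\le(1-\lambda^{d_i-1})_+\le(1-\lambda^{d_i})_++\delta$, and so
\begin{equation}\label{eq:uneven}
 \sum_i(1-\lambda^{d_i})_+\ \ge\ (\eta-5\delta)n\ \ge\ \eta n/2 .
\end{equation}

Finally, every $\rho>0$ satisfies $\ln\rho\le(\rho-1)-\frac12(1-\rho)_+^2$.
Sum this over $\rho=\lambda^{d_i}$, and use~\eqref{eq:mean},
\eqref{eq:uneven}, the Cauchy--Schwarz inequality and~\eqref{eq:delta}:
\[
 (\ln\lambda)\sum_id_i\ \le\ 5\delta n-\frac{\eta^2n}8\ \le\ -\frac{\eta^2n}{16}.
\]
As $0<\ln\lambda\le\delta$, the claim follows.
\end{proof}

\subsection{Running the process backwards}

\begin{claim}\label{cl:decode}
For every $d\in\mathbb{Z}^n$ and every level vector $y^2$, at most
$(2w)^n\lambda^{-\sum_id_i}$ of the $I$-bad pairs lead to $d$ and $y^2$.
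\end{claim}

\begin{proof}
Let $y$ be any vector that occurs while the process runs on a pair $(z,J)$,
and let $S$ be $S_T(y)$ or $S_\emptyset(y)$. The vectors $y$ and $z$ differ
only on $J$, so the utilities of any bundle at $y$ and at $z$ differ by at
most $nH$. At $y$, the bundle $S$ is at least as good as $S(z)$, which
contains $T$. Hence the utility of $S$ at $z$ is within $2nH$ of the maximum.
By (T2), for every $\ell$,
\begin{equation}\label{eq:choices}
 N_\ell(S,y)\ \le\ N_\ell(S,z)+n\ \le\ 2w\lambda^{\ell^*-\ell}.
\end{equation}

We now reconstruct the pair from $I$, $d$ and $y^2$, undoing one turn at a
time. We keep only those partial reconstructions that agree with at least one
pair leading to $d$ and $y^2$. Thus~\eqref{eq:choices} applies at every step.

Begin with Phase 2. Take the indices $i$ with $d_i\ge0$ in decreasing order.
Inductively we know the vector $y$ at the end of the turn of $j_i$. By
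Claim~\ref{cl:pattern} this turn did not stop at the cap, so $j_i$ is an item
of level $\ell^*+d_i$ in $S_\emptyset(y)$. By~\eqref{eq:choices} there are at
most $2w\lambda^{-d_i}$ candidates for $j_i$. Resetting the level of $j_i$ to
$\ell^*$ gives the vector before its turn.

We now know $y^1$ and every $j_i$ with $d_i\ge0$. In particular we know $T$,
so we can evaluate $S_T$. To undo Phase 1, take the indices $i\notin I$ in
decreasing order, and let $y$ be the vector at the end of the turn of $j_i$.
If $d_i\ge0$, then $j_i$ is already known. If $d_i<0$, then $j_i$ stopped
below the cap, so it is an item of level $\ell^*+d_i$ in $S_T(y)$. Again there
are at most $2w\lambda^{-d_i}$ candidates. In both cases, resetting the level
of $j_i$ to $0$ gives the vector before its turn.

This determines $J$, and $z$ is obtained from $y^2$ by setting the levels on
$J$ to $\ell^*$. We made exactly one choice for each index $i$, among at most
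$2w\lambda^{-d_i}$ candidates.
\end{proof}

\subsection{Counting}

The vectors $z$ and $y^2$ differ only on $J$, where all their levels are below
$L$. Hence $\Pr[z]=2^{\sum_id_i}\Pr[y^2]$. The probabilities of the vectors
$y^2$ sum to at most $1$, so Claim~\ref{cl:decode} gives
\[
 \sum_{(z,J)\ I\text{-bad}}\Pr[z]\ \le\ (2w)^n\sum_d(2/\lambda)^{\sum_id_i},
\]
where $d$ ranges over the integer vectors that satisfy~\eqref{eq:pattern}.

For such a vector, put $\sigma=-\sum_id_i\ge\Gamma n$. Since
$\delta(d_i)_+\le\lambda^{d_i}$, we have
\[
 \delta\sum_i|d_i|\ =\ \delta\sigma+2\delta\sum_i(d_i)_+\ \le\ \delta\sigma+4n .
\]
Also $\lambda e^\delta/2\le3/4$. Therefore
\[
 (2/\lambda)^{-\sigma}
 \ \le\ (\lambda e^\delta/2)^{\sigma}\,e^{4n}\prod_ie^{-\delta|d_i|}
 \ \le\ (3/4)^{\Gamma n}\,e^{4n}\prod_ie^{-\delta|d_i|}.
\]
The sum of $e^{-\delta|a|}$ over all integers $a$ is at most $3/\delta$. It
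follows that
\begin{equation}\label{eq:badmass}
 \sum_{(z,J)\ I\text{-bad}}\Pr[z]\ \le\
 \Bigl(\frac{6e^4\,w\,(3/4)^\Gamma}{\delta}\Bigr)^n .
\end{equation}

By (T1), each typical $z$ belongs to at least $(w/2)^n$ pairs, and the
experiment of Lemma~\ref{lem:hidden} picks one of them uniformly. Take a union
bound over the $2^n$ sets $I$. By~\eqref{eq:badmass} and~\eqref{eq:delta}, the
probability that $z$ is typical and (P2) fails is at most
\[
 \Bigl(\frac{24e^4(3/4)^\Gamma}{\delta}\Bigr)^n
 \ \le\ \Bigl(\frac{24e^4}{6000}\Bigr)^n\ \le\ \frac14 .
\]
Since $z$ is typical with probability at least $1/2$, this proves
Lemma~\ref{lem:hidden}. \qed

\section{Omitted Proofs from Section~\ref{sec:languages}}\label{app:upper}

\begin{proof}[Proof of Theorem~\ref{thm:dichotomy}(a)]
Let $\Lambda=O(\log m)$ be a power of two that is large enough for some set
$Z$ of $\Lambda$ consecutive integers to contain every $a$ with
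$1/(16m)\le2^a\le m$. Put $K=16r\Lambda^r$.

With probability $1/2$, the mechanism sells the grand bundle in a second-price
auction. Otherwise it does the following.
\begin{enumerate}
\item Put each player in a sample independently with probability $1/2$.
Sampled players receive nothing and pay nothing. Let $F$ be the largest
$v_i(M)$ in the sample, or $0$ if the sample is empty.
\item Give each item $j$ the price $p_j=2^{a_j}F/K$, where the $a_j$ are
independent and uniform on $Z$.
\item Visit the other players in a fixed order. Each buys a
utility-maximizing subset of the unsold items.
\end{enumerate}
No player can affect the options offered to that player, so the mechanism is
universally truthful. All valuations are supermodular, so Step 3 is submodular
function minimization, which takes polynomial time~\cite{GLS81}.

If some player has $v_i(M)\ge\OPT/2$, the second-price auction suffices.
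Otherwise, condition on the second branch, and on a fixed player with the
largest $v_i(M)$ being sampled. This event has probability $1/4$, and on it
$\OPT/m\le F\le\OPT/2$.

Fix an optimal allocation $(O_i)$. For each unsampled player $i$, and each
summand of $v_i$ that is positive on $O_i$, create an \emph{edge}. The edge
consists of the items of that summand that lie in $O_i$, and its weight is the
value of the summand on $O_i$. For $T\subseteq O_i$, the value $v_i(T)$ is at
least the total weight of the edges inside $T$. The total weight of all edges
is at most $\OPT$, and its expectation is at least $(\OPT-F)/2\ge\OPT/4$.

Let $\pi_j$ be the total weight of the edges containing $j$. Then
$\pi_j\le mF$ and $\sum_j\pi_j\le r\cdot\OPT$. Let $R$ be the set of items
with $\pi_j/2<Kp_j\le\pi_j$. Given the sample, each item with
$\pi_j\ge F/(8m)$ is in $R$ independently with probability $1/\Lambda$. The
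edges that touch the other items have total weight at most $F/8\le\OPT/16$.
So the total weight $Y$ of the edges inside $R$ satisfies
$\E Y\ge\frac3{16}\Lambda^{-r}\OPT$.

Let $B$ be the set of items that are eventually sold, and let $P$ be the
revenue. Each unsampled player $i$ could have bought $(O_i\cap R)\sm B$. So
the sum of the players' utilities is at least
\[
 Y-\sum_{j\in R\cap B}\pi_j-\sum_{j\in R}p_j\ \ge\ Y-2KP-\frac{r\cdot\OPT}{K}.
\]
The welfare is the sum of the utilities plus $P$, and both parts are
nonnegative. Thus $2K$ times the welfare is at least $Y-r\cdot\OPT/K$, whose
expectation is at least $\OPT/(8\Lambda^r)$. The ratio is therefore
$\Omega(1/(r\Lambda^{2r}))$.
\end{proof}

\end{document}
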